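# Two-voter obstructions and tight bounds for randomized mechanisms without money

Claude

*Autonomous unpublished manuscript*

## Abstract

Random dictatorship is a strategyproof 2-approximation for locating a facility on a network so as to minimize total distance. In 2009, Alon, Feldman, Procaccia and Tennenholtz asked whether some randomized strategyproof mechanism has a ratio bounded away from 2. We prove that none does on general networks.

The proof isolates an obstruction for two voters and lifts it to many. The same obstruction gives a structure theorem for truthful cardinal voting. With it we determine the optimal welfare guarantee of truthful-in-expectation voting over $m$ alternatives: $\Theta(m^{-2/3})$ for unit-range utilities and $\Theta((m\log m)^{-1/2})$ for unit-sum utilities.

## 1. Introduction

### 1.1 Facility location on networks

A *network* is a finite connected graph with positive edge lengths, viewed as a metric space that includes the interiors of its edges. Each of $n$ agents reports a point, and a mechanism returns a random point. An agent's cost is her expected distance to that point.

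The mechanism is *strategyproof* if no agent can ever lower her cost by misreporting. Its *ratio* is the worst case, over profiles, of the total cost divided by the optimal total cost.

**Previous results.** Random dictatorship, which returns a uniformly random report, has ratio $2-2/n$. Alon et al. [1] asked whether a ratio bounded away from 2 is possible. They conjectured that it is not, even on a cycle.

For cycles the conjecture is false. Rogowski and Dziubiński [15] obtained $7/4$ for odd $n$, and Chan, Lin and Wang obtained $3/2$ (see [16]). In particular, lower bounds proved on cycles cannot exceed $3/2$.

For general networks the question remained open. The lower bounds I know beyond the cycle come from linear programs for three agents: $13/12$ on a discrete graph (Meir [13]) and $1.0782$ on the continuous theta graph [16]. Stronger bounds are known when the facility is restricted to a set of candidate sites [6], but there the mechanism is not allowed to choose an agent's own location.

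**Theorem 1.** *Let $K\ge2$ be an integer and $n\ge 40K^{16}$. There is a network on which every randomized strategyproof mechanism for $n$ agents has ratio at least $2-23/K$. Hence the optimal ratio on general networks is $2-O(n^{-1/16})$.*

The theorem also holds for unweighted graphs with agents and facility restricted to vertices. The network depends on $n$, and the exponent $1/16$ is not optimized. Random dictatorship is optimal only in the limit:

**Proposition 2.** *For every $n\ge3$, every network has a strategyproof mechanism with ratio at most*
$$2-\frac2n-\frac{3/4-2/n}{10n+1}.$$

### 1.2 Truthful cardinal voting

There are $n$ voters and $m$ alternatives. Voter $i$ reports a utility vector $u_i\in\mathbb R^m$, and the mechanism returns a lottery in the simplex $\Delta$. It is *truthful* if no voter can raise her expected utility by misreporting. It has *guarantee* $\rho$ if its expected welfare is always at least $\rho\max_a\sum_i u_i(a)$. The quantity $1/\rho$ is often called the distortion.

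Utilities are normalized to be either *unit-range* (minimum 0, maximum 1) or *unit-sum* (nonnegative, with sum 1).

**Previous results.** Gibbard [8] characterized truthful *ordinal* mechanisms, which see only rankings. For cardinal mechanisms, characterizations are known under unanimity [9] or smoothness [2], but not in general.

- *Unit-range.* Filos-Ratsikas and Miltersen [7] proved $\rho=O(m^{-2/3})$ for ordinal mechanisms and for mixtures of one-voter mechanisms. For general truthful mechanisms they proved only $\rho<0.94$. Lee [12] achieved $\Omega(m^{-2/3})$. Although [12] calls this bound tight, the impossibility proved there is for ordinal mechanisms, and cardinal mechanisms can be strictly better than ordinal ones [5, 7].
- *Unit-sum.* Bhaskar, Dani and Ghosh [3] achieved $\Omega((m\log m)^{-1/2})$ and showed that this is optimal among truthful ordinal mechanisms. For general truthful mechanisms, Bhaskar and Ghosh [4] proved $\rho=O(m^{-1/2})$ and left the gap open.

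**Theorem 3.** *Let $n\ge m\ge16$. Every truthful mechanism has guarantee*

1. *at most $22\,m^{-2/3}$ for unit-range utilities;*
2. *at most $23/\sqrt{mL}$ for unit-sum utilities, where $L=\lfloor\frac14\log_2m\rfloor$.*

By [12] and [3], both bounds are tight up to constant factors. They hold whether or not ties are allowed. They assume no continuity, measurability, symmetry or unanimity.

### 1.3 Method

Our strategy resembles that of Eberl and Lederer's impossibility theorems for rank aggregation [10, 11]. They chain strategyproofness constraints in a base case with few voters. They then pass to larger electorates by cloning voters and by adding pairs of inverse voters, who cancel.

Our base case concerns randomized mechanisms and is proved by hand. It rests on one fact: *the marginal influence of a voter with utility $u$ does not change when another voter's utility $v$ is replaced by $v+tu$.*

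Section 2 proves a finite, error-tolerant consequence of this fact, and Section 3 lifts it to networks by a product construction. Section 4 uses the exact form to show that inverse voters must cancel, up to a one-voter term, and identifies that term by cloning. Section 5 deduces Theorem 3. Sections 4–5 can be read independently of Sections 2–3.

## 2. A two-voter obstruction

Fix an integer $K\ge2$ and put
$$\varepsilon=1/K,\qquad N=K^3,\qquad h=K/N,\qquad \delta=K^{-6}.$$
The set of alternatives is a disjoint union $A=X\cup Y\cup\{c\}$ with $|X|=|Y|=N$. Write $1_S$ for the indicator vector of $S$, and let $e=1_{\{c\}}$.

Voter 1 has three possible utility vectors:
$$u^0=1_X,\qquad u^1=1_X+(1-\varepsilon)e,\qquad u^2=1_X+e.$$
Voter 2 has the vectors
$$P_l=1_Y+(1-\varepsilon)e+lh\,u^0,\qquad Q_l=1_Y+e+lh\,u^1\qquad(0\le l\le N).$$
The latter are nonnegative, with sup-norm between 1 and $K$. Note that
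$$Q_0=1_{Y\cup\{c\}},\qquad Q_N=1_Y+K\,1_{X\cup\{c\}}.$$

Let $\mathcal P$ consist of the profiles $(u^s,P_l)$ and $(u^s,Q_l)$ for $s\in\{0,1\}$ and $0\le l\le N$, together with $(u^2,Q_N)$. Thus $|\mathcal P|=4N+5$.

At the profile $x^*=(u^1,P_0)$, alternative $c$ is almost ideal for both voters. The next lemma shows that it is nevertheless rarely chosen. Hypothesis (b) will hold because, at those two profiles, $c$ is indistinguishable from $N$ other alternatives.

**Lemma 4.** *Let $M:\mathcal P\to\mathbb R_{\ge0}^A$ satisfy $\sum_aM_a(x)\le1$ for all $x$. Suppose that:*

*(a) if $x,x'\in\mathcal P$ differ in only one voter's vector, and that vector is $v$ in $x$, then $v\cdot M(x)\ge v\cdot M(x')-\delta\|v\|_\infty$;*

*(b) $M_c(u^0,Q_0)\le1/N$ and $M_c(u^2,Q_N)\le1/N$.*

*Then $M_c(x^*)\le 11/K$.*

*Proof.* As in a cyclic monotonicity argument [17], we sum incentive constraints around the quadrilateral $P_0,Q_0,Q_N,P_N$.

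For $s\in\{0,1\}$ let $G_s(v)=v\cdot M(u^s,v)$, and let $H=G_1-G_0$. By (a) for voter 2,
$$(v'-v)\cdot M(u^s,v)-K\delta\ \le\ G_s(v')-G_s(v)\ \le\ (v'-v)\cdot M(u^s,v')+K\delta. \tag{1}$$

*The side from $Q_0$ to $Q_N$.* Apply (1), and then (a) for voter 1 with true vector $u^1$:
$$\begin{aligned}
H(Q_{l+1})-H(Q_l)&\ge h\,u^1\cdot\big(M(u^1,Q_l)-M(u^0,Q_{l+1})\big)-2K\delta\\
&\ge h\,u^1\cdot\big(M(u^0,Q_l)-M(u^0,Q_{l+1})\big)-3K\delta.
\end{aligned}$$
The sum over $l$ telescopes. Since $0\le u^1\cdot M\le1$,
$$H(Q_N)-H(Q_0)\ge-h-3NK\delta. \tag{2}$$

*The side from $P_0$ to $P_N$.* Apply (1), and then (a) with true vector $u^0$:
$$\begin{aligned}
H(P_{l+1})-H(P_l)&\le h\,u^0\cdot\big(M(u^1,P_{l+1})-M(u^0,P_l)\big)+2K\delta\\
&\le h\,u^0\cdot\big(M(u^0,P_{l+1})-M(u^0,P_l)\big)+3K\delta.
\end{aligned}$$
Hence
$$H(P_N)-H(P_0)\le h+3NK\delta. \tag{3}$$

*The side from $P_0$ to $Q_0$.* Here $Q_0-P_0=\varepsilon e$, so (1) and (b) give
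$$H(Q_0)-H(P_0)\ge\varepsilon M_c(x^*)-\varepsilon/N-2K\delta. \tag{4}$$

*The side from $P_N$ to $Q_N$.* Adding the two constraints (a) between $(u^1,Q_N)$ and $(u^2,Q_N)$ gives
$$\varepsilon\big(M_c(u^2,Q_N)-M_c(u^1,Q_N)\big)\ge-2\delta.$$
By (b), $M_c(u^1,Q_N)\le1/N+2K\delta$. Also $Q_N-P_N=(K-1+\varepsilon)e$. So (1) and $M\ge0$ give
$$H(Q_N)-H(P_N)\le K/N+2K^2\delta+2K\delta. \tag{5}$$

Combining (2)–(5),
$$\varepsilon M_c(x^*)\le\frac{3K+\varepsilon}{N}+(6K^4+2K^2+4K)\delta\le\frac4{K^2}+\frac7{K^2}.\qquad\blacksquare$$

## 3. Facility location

We keep the notation of Section 2. Let $r=\lfloor n/2\rfloor$, so that $r\ge20K^{16}$.

We form $r$ pairs of agents and give each pair its own copy of $A$. The mechanism can avoid choosing alternatives by placing the facility at an agent's location. The point of using many independent pairs is that a typical pair has almost no influence on how often this happens.

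### 3.1 The network

A permutation $\pi$ of $A$ acts on vectors by $(\pi v)(\pi a)=v(a)$. Let $T$ be the finite set of all vectors $\pi v/\|v\|_\infty$, where $v$ occurs in $\mathcal P$ and $\pi$ is any permutation. Every $t\in T$ lies in $[0,1]^A$ and has maximum 1.

Form a complete bipartite graph between *centers* $a\in A^r$ and *sites* $(j,t)\in[r]\times T$. The edge between $a$ and $(j,t)$ has length $3-2t(a_j)\in[1,3]$. Let $(Z,d)$ be the shortest-path metric on the vertex set. Then:

- $d((j,t),a)=3-2t(a_j)$, since any other path has at least three edges.
- $d((j,t),(j',t'))=2$ if $j\ne j'$, since some center has $t(a_j)=t'(a_{j'})=1$.
- $d((j,t),(j,t'))\le4$, and $Z$ has diameter at most 6.

To control the interiors of edges we take a Cartesian power. Let $R=6K^6$. The network $G$ has vertex set $Z^R$. Two vertices are adjacent if they differ in exactly one coordinate. If their entries there are $z$ and $z'$, the edge has length $d(z,z')/R\le\delta$.

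The distance in $G$ between vertices $\mathbf z$ and $\mathbf z'$ is $\frac1R\sum_s d(z_s,z'_s)$. We identify $Z$ with the diagonal of $Z^R$, which is an isometric copy of it.

Fix a strategyproof mechanism on $G$ with ratio $\alpha$. For reports in $Z$, round its output to a nearest vertex, and let $y\in Z$ be a uniformly random coordinate of that vertex. Rounding changes distances by at most $\delta/2$. Taking a random coordinate preserves the expected distance to each point of $Z$. Therefore the mechanism that outputs $y$ has two properties:

- No agent gains more than $\delta$ by misreporting within $Z$.
- Its total cost exceeds that of the original mechanism by at most $n\delta/2\le r/K$.

### 3.2 A random profile

Let $\mu$ be the distribution on $\mathcal P$ that gives mass $1-\varepsilon$ to $x^*$ and spreads the remaining mass uniformly over the other profiles. Then $\mu(x)\ge1/(5K^4)$, so
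$$r\mu(x)\ge4K^{12}\qquad\text{for all }x\in\mathcal P. \tag{6}$$

For each $j\in[r]$, draw $x_j\sim\mu$ and a uniform permutation $\pi_j$ of $A$, all independently. If $x_j=(u,v)$, place the two agents of pair $j$ at the sites $(j,\pi_ju)$ and $(j,\pi_jv/\|v\|_\infty)$. If $n$ is odd, place the last agent at a fixed site.

For $x\in\mathcal P$ and $a\in A$, define
$$\begin{aligned}
M_a(x)&=\frac1r\sum_j\Pr[\,y\text{ is a center and }y_j=\pi_j(a)\mid x_j=x\,],\\
q(x)&=\sum_aM_a(x),\\
\lambda(x)&=\frac1r\sum_j\Pr[\,y\in\{j\}\times T\mid x_j=x\,].
\end{aligned}$$

The events $y\in\{j\}\times T$ are disjoint, so $\sum_x\mu(x)\lambda(x)\le1/r$. By (6),
$$\lambda(x)\le\delta^2/4. \tag{7}$$

Let $I$ be the indicator that $y$ is a center, and let $q_0=\mathbb EI$. By Cauchy–Schwarz and the independence of the $x_j$,
$$\mu(x)\,|q(x)-q_0|=\Big|\operatorname{Cov}\Big(I,\ \frac1r\sum_j\mathbf 1[x_j=x]\Big)\Big|\le\frac12\sqrt{\frac{\mu(x)}r}.$$
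By (6) again,
$$|q(x)-q_0|\le\delta/4. \tag{8}$$

**Lemma 5.** *This map $M$ satisfies the hypotheses of Lemma 4.*

*Proof.* Clearly $M\ge0$ and $q\le1$.

Fix $t\in T$ and $x\in\mathcal P$, and consider the distance from $y$ to the site $(j,\pi_jt)$. It is $3-2t(a)$ if $y$ is a center with $y_j=\pi_j(a)$. It is 2 if $y$ is a site of another pair. It lies in $[0,4]$ if $y$ is a site of pair $j$. Hence
$$\Big|\frac1r\sum_j\mathbb E\big[d((j,\pi_jt),y)\mid x_j=x\big]-\big(2+q(x)-2\,t\cdot M(x)\big)\Big|\le2\lambda(x). \tag{9}$$

For (a), let $x,x'$ differ in one voter, whose vector in $x$ is $v$, and put $t=v/\|v\|_\infty$. With $\pi_j$ and all other pairs fixed, changing $x_j$ from $x$ to $x'$ is a misreport by a single agent located at $(j,\pi_jt)$. She gains at most $\delta$. Average this inequality over $j$, $\pi_j$ and the other pairs, and apply (9) to both $x$ and $x'$:
$$t\cdot M(x)\ge t\cdot M(x')-\tfrac12|q(x)-q(x')|-\lambda(x)-\lambda(x')-\tfrac\delta2.$$
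By (7) and (8), the total error is at most $\delta/4+\delta^2/2+\delta/2\le\delta$. This proves (a).

For (b), condition on $x_j=(u^0,Q_0)$. The reports of pair $j$ then depend only on the set $\pi_j(X)$. Given this set, $\pi_j(c)$ is uniform on its complement and independent of $y$. So $M_c(u^0,Q_0)\le1/(N+1)$. For $(u^2,Q_N)$ the reports depend only on $\pi_j(Y)$, and the same argument applies. ∎

### 3.3 Proof of Theorem 1

By Lemmas 4 and 5, $M_c(x^*)\le11/K$. The vector $u^1+P_0$ equals 1 on $X\cup Y$ and is at most 2 at $c$. Thus
$$(u^1+P_0)\cdot M(x^*)\le q(x^*)+11/K.$$

Apply (9) to $t=u^1$ and to $t=P_0$. Averaged over $j$, the expected total cost of pair $j$ given $x_j=x^*$ is at least
$$4+2q(x^*)-2\big(q(x^*)+11/K\big)-4\lambda(x^*)\ge4-23/K.$$
So the expected total cost of the original mechanism is at least
$$r(1-\varepsilon)(4-23/K)-r/K\ge r(4-28/K).$$

Now consider the center $(\pi_1(c),\dots,\pi_r(c))$. It costs $2+4\varepsilon$ for a pair with $x_j=x^*$, at most 6 for any other pair, and at most 3 for a leftover agent. The expected optimum is therefore at most
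$$r(2+8\varepsilon)+3\le r(2+9/K).$$

It follows that
$$\alpha\ge\frac{4-28/K}{2+9/K}\ge2-\frac{23}K.\qquad\blacksquare$$

All edge lengths are rational, and all reports and comparison points used above are vertices. Scaling and subdividing $G$ therefore gives the same bound for unweighted graphs in the vertex-only model.

### 3.4 Proof of Proposition 2

Draw independent weights $w_i$ uniformly from $[4,5]$. Choose a point $y(w)$ attaining
$$\Phi(w;x)=\min_y\sum_iw_i\,d(x_i,y).$$
The objective is concave between consecutive vertices and reports, so we may choose $y(w)$ from this finite set, breaking ties in a fixed order. This rule has ratio at most $5/4$.

The function $\Phi$ is concave in $w_i$, with supergradient $d(x_i,y(w))$. So the truthful cost of agent $i$ is
$$\mathbb E\big[\Phi(5,w_{-i};x)-\Phi(4,w_{-i};x)\big],$$
which is 9-Lipschitz in $x_i$. By the triangle inequality, reporting $x_i'$ gains her at most $10\,d(x_i,x_i')$.

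Under random dictatorship, the same report loses her exactly $d(x_i,x_i')/n$. As in [14], we use this loss to offset the gain. Run the weighted rule with probability $\theta=1/(10n+1)$ and random dictatorship otherwise. The mixture is strategyproof because $10\theta=(1-\theta)/n$. Its ratio is at most $(1-\theta)(2-2/n)+5\theta/4$, which is the stated bound. ∎

## 4. The structure of truthful cardinal mechanisms

Let $n\ge2$. Call a measurable map $M:(\mathbb R^m)^n\to\Delta$ a *regular scheme* if it is anonymous (invariant under permuting voters), neutral (equivariant under permuting alternatives), and satisfies
$$u\cdot M(u,w)\ge u\cdot M(u',w)\quad\text{for almost every }(u,u',w). \tag{10}$$
Here $w$ lists the other $n-1$ reports. Section 5 reduces arbitrary truthful mechanisms to regular schemes.

**Theorem 6.** *For every regular scheme $M$ there are a compact permutation-invariant set $C\subseteq\Delta$ and a measurable map $D:\mathbb R^m\to\Delta$ with the following properties.*

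1. *For almost every $u$, the point $D(u)$ lies in $C$ and maximizes $u\cdot p$ over $p\in C$.*
2. *For every alternative $c$ and almost every profile,*
$$M_c(u_1,\dots,u_n)\le\frac1n\sum_{i=1}^n\big(D_c(u_i)+D_c(-u_i)\big). \tag{11}$$

Informally, $D(u)$ is the outcome when all voters report $u$. For example, for a majority vote between two random alternatives, the right side of (11) is $2/m$.

### 4.1 The shear identity

**Lemma 7.** *Let $D:\mathbb R^m\to\Delta$ be measurable, with $u\cdot D(u)\ge u\cdot D(u')$ for almost every $(u,u')$. Let $C$ be the essential range of $D$, and let $h_C(u)=\max_{p\in C}u\cdot p$. Then for almost every $u$ we have $D(u)\in C$, $u\cdot D(u)=h_C(u)$ and $D(u)=\nabla h_C(u)$.*

*Proof.* The set $C$ is compact, and $D(u)\in C$ almost everywhere. For almost every $u$, the closed half-space $\{p:u\cdot p\le u\cdot D(u)\}$ contains $D(u')$ for almost every $u'$. It therefore contains $C$. So $D(u)$ is a maximizer, and hence a subgradient of $h_C$ at $u$. Finally, $h_C$ is convex and Lipschitz, so it is differentiable almost everywhere. ∎

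Write $\partial_{i,b}$ for the distributional derivative in coordinate $b$ of $u_i$. Lemma 7 and Fubini's theorem give $\partial_{i,b}(u_i\cdot M)=M_b$. Equality of mixed derivatives and the product rule then give
$$\partial_{i,a}M_b=\partial_{i,b}M_a,\qquad \sum_au_{i,a}\,\partial_{i,b}M_a=0. \tag{12}$$
A differential approach was used for twice continuously differentiable schemes in [2]. Distributions allow us to include discontinuous rules such as majority voting.

For $i\ne j$, let $V_{ij}=\sum_cu_{i,c}\,\partial_{j,c}$. This vector field generates the volume-preserving shears $u_j\mapsto u_j+tu_i$. A distribution annihilated by $V_{ij}$ is invariant under these shears. By (12),
$$V_{ij}\,\partial_{i,b}M_a=\sum_cu_{i,c}\,\partial_{i,b}\partial_{j,a}M_c=\partial_{j,a}\sum_cu_{i,c}\,\partial_{i,b}M_c=0. \tag{13}$$
This is the exact form of the two-voter fact from Section 1.3.

### 4.2 Inverse voters cancel

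**Lemma 8.** *There are bounded measurable maps $f$ and $g$ such that, almost everywhere,*
$$M(u,w)+M(-u,w)=f(u)+g(w). \tag{14}$$

*Proof.* Let $T_{abc}=\partial_{1,b}\partial_{2,c}M_a$. We display only its first two arguments.

The field $V_{12}$ commutes with $\partial_{2,c}$, and $V_{21}$ commutes with $\partial_{1,b}$. By (13), both fields annihilate $T_{abc}$. So $T_{abc}$ is invariant under each step of
$$(u,v)\mapsto(u+v,v)\mapsto(u+v,-u)\mapsto(v,-u).$$

By (12), $T_{abc}=T_{bac}=T_{cba}$, so $T$ is symmetric in all three indices. Anonymity now gives $T_{abc}(u,v)=T_{acb}(v,u)=T_{abc}(v,u)$. Consequently,
$$T_{abc}(u,v)=T_{abc}(v,-u)=T_{abc}(-u,v).$$

Put $S(u,w)=M(u,w)+M(-u,w)$. The last identity says that $\partial_{1,b}\partial_{2,c}S=0$. By anonymity, $\partial_{1,b}\partial_{j,c}S=0$ for every $j\ge2$. Hence every mollification of $S$ satisfies
$$S(u,w)-S(u,w')-S(u',w)+S(u',w')=0.$$
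So does $S$ itself, almost everywhere. Fixing a suitable $(u',w')$ by Fubini's theorem gives (14). ∎

### 4.3 Cloning

Exact clones form a null set, so we perturb them. Let $z_1,\dots,z_n$ be independent, with a common smooth, permutation-invariant density supported in $[-1,1]^m$. For $\eta>0$ put
$$D_\eta(x)=\mathbb E\,M(x+\eta z_1,\dots,x+\eta z_n).$$
Along some sequence $\eta\to0$, the maps $D_\eta$ converge weak-$*$ in $L^\infty$ to a map $D:\mathbb R^m\to\Delta$. All limits in $\eta$ below are along this sequence.

**Lemma 9.** *The map $D$ has property 1 of Theorem 6. After moving a constant between $f$ and $g$ in (14),*
$$D(x)+D(-x)=nf(x)\quad\text{almost everywhere}. \tag{15}$$

*Proof.* Fix $x$ and $x'$. Replace the reports $x+\eta z_i$ one at a time by $x'+\eta z_i'$, where the $z_i'$ are independent copies of the $z_i$. All these vectors have a joint density, so (10) applies at each step. Each step raises $x\cdot M$ by at most $2\eta$. Thus
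$$x\cdot D_\eta(x)\ge x\cdot D_\eta(x')-2n\eta.$$
In the limit, $D$ satisfies the hypothesis of Lemma 7. It is neutral almost everywhere, so its essential range $C$ is permutation-invariant. This proves property 1.

For (15), define
$$w_\eta=\eta(z_2-z_1,\dots,z_n-z_1),\qquad B_\eta(x)=\mathbb E\,M(x+\eta z_1,w_\eta).$$
Let $k_x$ be the density of $(x+\eta z_1,\dots,x+\eta z_n)$, and let $\tilde k_x$ be the density of $(x+\eta z_1,w_\eta)$. Both are smooth and compactly supported. The shears $u_j\mapsto u_j-u_1$, for $j\ge2$, carry the first to the second. By anonymity and then (13),
$$\partial_bD_\eta(x)=\sum_i\langle\partial_{i,b}M,k_x\rangle=n\langle\partial_{1,b}M,k_x\rangle=n\langle\partial_{1,b}M,\tilde k_x\rangle=n\,\partial_bB_\eta(x).$$
Hence $D_\eta-nB_\eta$ is constant.

Let $\psi$ be a smooth compactly supported probability density on $\mathbb R^m$. Translating $\psi$ by $\pm\eta z_1$ changes it by $O(\eta)$ in $L^1$. Since $w_\eta$ has a density, (14) gives
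$$\int\psi(x)\big(B_\eta(x)+B_\eta(-x)\big)\,dx=\int\psi f+\mathbb E\,g(w_\eta)+O(\eta).$$
Therefore
$$\int\psi(x)\big(D_\eta(x)+D_\eta(-x)-nf(x)\big)\,dx$$
is within $O(\eta)$ of a vector that does not depend on $\psi$. Letting $\eta\to0$ shows that $D(x)+D(-x)-nf(x)$ is almost everywhere constant. We absorb this constant into $f$. ∎

### 4.4 Proof of Theorem 6

It remains to prove (11). Fix $c$, let $e_c$ be the corresponding unit vector, and put
$$\Psi(u_1,\dots,u_n)=M_c(u_1,\dots,u_n)-\sum_if_c(u_i).$$
By (15), we must show that $\Psi\le0$ almost everywhere.

Fix $\gamma>0$ and consider $u'$ with $\|u'-e_c\|_\infty\le\gamma$. Apply (10) to a voter with true vector $-u'$ who reports $-u$. Almost everywhere, this gives
$$M_c(-u',w)\le M_c(-u,w)+2\gamma.$$
By (14),
$$M_c(u,w)-f_c(u)=g_c(w)-M_c(-u,w)\le M_c(u',w)-f_c(u')+2\gamma.$$

Apply this to the voters one at a time. For almost every pair of profiles $\mathbf u,\mathbf u'$ with every $u_i'$ within $\gamma$ of $e_c$,
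$$\Psi(\mathbf u)\le\Psi(\mathbf u')+2n\gamma.$$

Now average over $u_i'=x+\eta z_i$, where $\eta\le\gamma/2$ and $x$ is drawn independently from a smooth density $\psi$ supported within $\gamma/2$ of $e_c$. Let $\eta\to0$ and use (15). For almost every $\mathbf u$,
$$\Psi(\mathbf u)\le\int\psi\,(D_c-nf_c)+2n\gamma=-\int\psi(x)D_c(-x)\,dx+2n\gamma\le2n\gamma.$$
Letting $\gamma\to0$ along a sequence finishes the proof. ∎

## 5. Proof of Theorem 3

### 5.1 Reduction to regular schemes

For a nonconstant $u\in\mathbb R^m$, obtain $\hat u$ by subtracting the minimum coordinate and then scaling to unit range or unit sum, as appropriate. The map $u\mapsto\hat u$ is continuous, commutes with permutations, and preserves preferences over lotteries.

**Lemma 10.** *If a truthful mechanism $J$ has guarantee $\rho$, then some regular scheme $M$ satisfies*
$$\sum_i\hat u_i\cdot M(\mathbf u)\ge\rho\max_a\sum_i\hat u_i(a)\quad\text{almost everywhere}. \tag{16}$$

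*Proof.* Partition $\mathbb R^m$ into half-open cubes of side $\tau$. In each cube choose a point with distinct coordinates. Let $M^\tau$ replace each report by the chosen point of its cube, normalize it, and apply $J$.

The map $M^\tau$ is measurable, and no voter gains more than $2\tau$ by misreporting. It satisfies (16) with the rounded vectors in place of the $u_i$. As $\tau\to0$, the normalized rounded vectors converge to $\hat u_i$ boundedly and almost everywhere.

Take a weak-$*$ limit of $M^\tau$ along a sequence $\tau\to0$. Integrating against nonnegative compactly supported test functions shows that the limit takes values in $\Delta$, satisfies (10) for every voter, and satisfies (16). Averaging over all permutations of voters and alternatives preserves these properties and gives a regular scheme. ∎

### 5.2 The hard profiles

Take $M$ from Lemma 10, and take $C$ and $D$ from Theorem 6. Since $C$ is permutation-invariant, any maximizer $p\in C$ of $u\cdot p$ has $p_a\ge p_b$ whenever $u_a>u_b$. So for almost every $u$, if $c$ has rank $\ell$ in $u$, then
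$$D_c(u)\le\frac1\ell,\qquad D_c(-u)\le\frac1{m+1-\ell}. \tag{17}$$

We use profiles modelled on those for ordinal mechanisms in [7]. Fix an alternative $c$. A *base profile* consists of $s$ *supporters*, described below, and $n-s$ *fillers*. A filler has utility 1 for one alternative other than $c$, and utility 0 for all the rest.

We perturb the base profile slightly to break ties. Each filler will rank $c$ in position $\lceil m/2\rceil$, and each supporter will rank $c$ in a specified position at most $m/2$. Such perturbations form a nonempty open set in every neighbourhood of the base profile. We may therefore choose them, tending to the base profile, so that all the almost-everywhere statements above hold.

Suppose that $D_c(u_i)\le\beta+o(1)$ for each supporter. By (11) and (17),
$$M_c\le\frac{s\beta}n+\frac4m+o(1).$$
Suppose also that, in the base profile, $c$ has welfare $W$ and every other alternative has welfare at most $W'$. Then (16) gives, in the limit,
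$$\rho\le\frac{s\beta}n+\frac4m+\frac{W'}W. \tag{18}$$

**Unit-range utilities.** Let $k=\lfloor m^{1/3}\rfloor$ and $s=\lceil n/k\rceil\le2n/k$. A supporter has utility 1 for $k$ alternatives other than $c$, utility $1/2$ for $c$, and utility 0 for the rest. She ranks $c$ in position $k+1\le m/2$, so we may take $\beta=1/k$. Also $W\ge n/(2k)$.

The profile contains at most $sk+n\le3n$ entries equal to 1. Assign them cyclically to the $m-1$ alternatives other than $c$. Then
$$W'\le\frac{3n}{m-1}+1\le\frac{5n}m.$$
By (18) and $k\ge m^{1/3}/2$,
$$\rho\le\frac2{k^2}+\frac4m+\frac{10k}m\le22\,m^{-2/3}.$$

**Unit-sum utilities.** Write $p(S)=\sum_{a\in S}p_a$. Let $\varphi(k)=\max_{p\in C}p(S)$, where $S$ is any set of size $k$. This is well defined because $C$ is permutation-invariant. The function $\varphi$ is nondecreasing, with values in $[0,1]$. So some $k\in\{1,2,4,\dots,2^{L-1}\}$ satisfies
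$$\varphi(2k)-\varphi(k)\le1/L.$$
Note that $2k\le m^{1/4}$.

A supporter has utility vector $(2\cdot1_X+1_Y)/(3k)$, where $X$ and $Y$ are disjoint sets of size $k$ and $c\in Y$. The sets depend on the supporter. We break ties so that $c$ is last within $Y$, and hence has rank $2k$.

Let $u$ be her perturbed vector and let $p=D(u)$. Comparing $p$ with a point of $C$ that gives $X$ mass $\varphi(k)$, we get
$$2p(X)+p(Y)\ge2\varphi(k)-o(1).$$
Since $p(X\cup Y)\le\varphi(2k)$,
$$p(Y)=2p(X\cup Y)-\big(2p(X)+p(Y)\big)\le2/L+o(1).$$
Within $Y$, alternative $c$ has the smallest probability. So we may take $\beta=2/(kL)$.

Let $s=\lceil nk\sqrt{L/m}\,\rceil$. We have $1\le nk\sqrt{L/m}\le n$, so $s\le n$ and $s\le2nk\sqrt{L/m}$. The welfare of $c$ is
$$W=\frac s{3k}\ge\frac n3\sqrt{\frac Lm}.$$

Assign the supporters' sets $(X\cup Y)\setminus\{c\}$ cyclically among the alternatives other than $c$. Do the same with the fillers' favourites. Then
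$$W'\le\frac2{3k}\Big(\frac{2ks}{m-1}+1\Big)+\frac n{m-1}+1\le\frac{5n}m.$$
By (18),
$$\rho\le\frac4{\sqrt{mL}}+\frac4m+\frac{15}{\sqrt{mL}}\le\frac{23}{\sqrt{mL}}.\qquad\blacksquare$$
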